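# Universality of the Jacobi ensemble for blocks of random eigenvector matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The squared singular values of a block of a Haar orthogonal matrix form a Jacobi ensemble. We prove that the fine asymptotic properties of this ensemble persist when the Haar matrix is replaced by the eigenvector matrix of a real Wigner or sample covariance matrix. The block has dimensions proportional to the matrix size, and its columns come from finitely many spectral intervals. The entries of the underlying matrix need only be independent and standardized, with subexponential tails. The bulk statistics are given by the $\mathrm{Sine}_1$ process. If both edges are soft, every squared singular value is approximated by a root of a Jacobi polynomial to within $N^\varepsilon$ local spacings, and the extreme ones have Tracy–Widom fluctuations. Applications concern principal components, $F$-matrices and free fermions.

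## 1. Introduction

Let $P$ and $Q$ be orthogonal projections in $\mathbb R^N$ of ranks $q$ and $p$. For dimensional reasons, $QPQ$ has on the range of $Q$ at least $(p-q)_+$ eigenvalues $0$ and $(p+q-N)_+$ eigenvalues $1$. The remaining $n=\min(p,q,N-p,N-q)$ eigenvalues $\lambda_1\le\dots\le\lambda_n$ are squared cosines of principal angles between the two ranges. If one range is uniformly distributed, they form the Jacobi ensemble with density proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|\prod_{i=1}^n\lambda_i^{(a-1)/2}(1-\lambda_i)^{(b-1)/2},\qquad a=|p-q|,\quad b=|N-p-q| \tag{1.1}$$
[see Collins (2005)]. Wachter (1980) found the limiting spectral distribution and Johnstone (2008) the Tracy–Widom limit of $\lambda_n$. Dette and Nagel (2009) approximated all eigenvalues simultaneously by the roots of the Jacobi polynomial $P_n^{(a,b)}(1-2x)$, with an error of order $\{\log n/(a+b)\}^{1/4}$. They applied this to $F$-matrices of normal data.

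In applications the random subspace is computed from data, and its uniform distribution depends on a normality assumption. When the subspace is the whole column space of a data matrix, normality has been removed from the local law by Erdős and Farrell (2013) and from the Tracy–Widom limit by Han, Pan and Zhang (2016). In that case $P$ is a rational function of the data. A subspace of principal components is different. It is obtained by cutting the spectrum between two eigenvalues at distance about $1/N$.

Silverstein (1981, 1990) asked in what sense the eigenvector matrix of non-normal data is asymptotically Haar distributed. Global sums of squared entries were studied by Bai, Miao and Pan (2007), Benaych-Georges (2012) and Bao, Pan and Zhou (2014). Normal limits for entries and overlaps are given by Bourgade and Yau (2017), Marcinek and Yau (2022), Benigni and Cipolloni (2022) and Benigni and Lopatto (2026). For a block containing a positive fraction of all $N^2$ entries, asymptotic freeness gives Wachter's law. These results do not locate the individual singular values of the block or identify their fluctuations.

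This paper does both, without smoothness or moment matching assumptions. Section 2 proves the approximation by roots of Jacobi polynomials on the scale of the local spacing. Section 3 identifies the bulk and soft edge statistics, and Section 4 contains applications. We consider real matrices and proportional dimensions, and we do not treat hard edges.

The proofs rest on an approximate version of the loop equation of (1.1), which is derived in the Appendix. It combines integration by parts along rotations, used for Haar matrices by Pastur and Vasilchuk (2000), with the cumulant expansion [see Khorunzhy, Khoruzhenko and Pastur (1996) and He, Knowles and Rosenthal (2018)]. Small spectral gaps are removed by a smooth cutoff, as in Tao and Vu (2011). The main new ingredient is a bound on the resolvent of $QPQ$ that holds simultaneously on all spectral scales contributing to the derivative of $P$. Limits are identified by the theorem of Bourgade and Huang (2026), which has also been applied to polynomials in Wigner matrices [see arXiv:2612.10014].

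## 2. Strong approximation by roots of Jacobi polynomials

Fix $c>0$. Let $X_{ij}$ be independent real random variables with mean $0$, variance $1$ and $\mathbb P(|X_{ij}|\ge t^{1/c})\le e^{-t}$ for $t\ge1/c$. We consider two models.

**(W)** $H$ is the symmetric $N\times N$ matrix with entries $X_{ij}/\sqrt N$ for $i\le j$. Its eigenvalues are $\mu_1\ge\dots\ge\mu_N$, with orthonormal eigenvectors $\psi_1,\dots,\psi_N$. We put $N'=N$.

**(C)** $X=(X_{ij})$ is $N\times M$, and $M/N$ has a positive finite limit. The $\psi_k$ are orthonormal eigenvectors of $XX^T/N$ with eigenvalues $\mu_k^2$, where $\mu_1\ge\dots\ge\mu_N\ge0$. We put $N'=\min(M,N)$ and
$$H=\frac1{\sqrt N}\begin{pmatrix}0&X\\X^T&0\end{pmatrix}.$$

Let $J\subset\{1,\dots,N\}$ have $q$ elements. Call $k\in\{1,\dots,N-1\}$ a *boundary index* if exactly one of $k,k+1$ belongs to $J$. We assume that distinct boundary indices differ by at least $cN$ and that each lies in $[cN',(1-c)N']$. In model (C) with $M\le(1-c)N$, the boundary index $M$ is also allowed. The main example is $J=\{1,\dots,q\}$.

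Let $P_J=\sum_{k\in J}\psi_k\psi_k^T$, and let $Q$ be any deterministic orthogonal projection of rank $p$. We assume that $p_0=p/N$ and $q_0=q/N$ lie in $[c,1-c]$. The eigenvalues $\lambda_1\le\dots\le\lambda_n$ of $QP_JQ$ are defined as in Section 1. If $Q$ projects on $p$ coordinates, they are the nontrivial squared singular values of a $p\times q$ block of $(\psi_1,\dots,\psi_N)$. Put
$$r_\pm=\Big(\sqrt{p_0(1-q_0)}\pm\sqrt{q_0(1-p_0)}\Big)^2,\qquad \rho(x)=\frac{\sqrt{((r_+-x)(x-r_-))_+}}{2\pi x(1-x)} .$$
The edges $r_\pm$ stay away from $0$ and $1$ under the condition
$$a\ge cN,\qquad b\ge cN. \tag{2.1}$$

**Theorem 2.1.** *Assume (2.1), and let $x_1<\dots<x_n$ be the roots of $P_n^{(a,b)}(1-2x)$. In both models, for all $\varepsilon,D>0$ and all sufficiently large $N$, uniformly in $Q$,*
$$\mathbb P\Big(|\lambda_k-x_k|>\frac{N^{-2/3+\varepsilon}}{\min(k,n+1-k)^{1/3}}\ \text{ for some }k\Big)\le N^{-D}.$$

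The proof needs some preparation. Passing to the complement of $J$ replaces $\lambda$ by $1-\lambda$ and exchanges $a$ and $b$. We may therefore assume $N\notin J$.

Fix a small $\varepsilon>0$ and put
$$L=N^\varepsilon,\qquad \eta_0=N^{-1-\varepsilon^2}.$$
We write $A\lesssim B$ if $|A|\le L^CB$ for large $N$, with $C$ independent of $\varepsilon$. In bounds for derivatives of order $k$ the exponent may be $C(k+1)$. The notation $A\asymp B$ means that $A/B$ lies between two positive constants. A statement holds *with overwhelming probability* (w.o.p.) on an event if the probability that the event occurs and the statement fails is $O(N^{-D})$ for every $D$.

Let $R(w)=(H-w)^{-1}$. We use the following known facts, in which $\delta>0$ is arbitrary.

**(F1)** Let $w$ be bounded, with $|\operatorname{Im}w|\ge1/N$, and in model (C) let $\operatorname{Re}w$ be bounded away from $0$. For deterministic unit vectors $u,v$, w.o.p. and uniformly in $w$,
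$$|u^TR(w)v|\le N^\delta,\qquad |R_{ii}(w)-R_{jj}(w)|\le N^\delta(N|\operatorname{Im}w|)^{-1/2}.$$
In model (C) the indices $i,j$ must belong to the same diagonal block.

**(F2)** W.o.p. $\|H\|\le C$, and $|\mu_k-\gamma_k|\le N^{-1+\delta}$ for $cN'\le k\le(1-c)N'$, where the $\gamma_k$ are the deterministic classical locations. In model (C) with $M\le(1-c)N$, $\mu_M$ is w.o.p. bounded away from $0$.

**(F3)** For $cN'\le k\le(1-c)N'$ we have $\mathbb P(\mu_k-\mu_{k+1}\le N^{-1-\delta})\to0$.

Facts (F1) and (F2) follow from the local laws of Erdős, Yau and Yin (2012) and Bloemendal et al. (2014), extended to the scale $1/N$ by monotonicity. Fact (F3) is the gap theorem of Tao and Vu (2011, 2012).

We replace $J$ by deterministic sets of energies. For each boundary index $k\le(1-c)N'$ choose an endpoint $E_k\in\eta_0\mathbb Z$ with $|E_k-\gamma_k|\le L/N$. For the boundary index $M$ use a fixed endpoint in the gap between $0$ and $\mu_M$. If $1\in J$, add a fixed endpoint above the spectrum. Let $\mathcal I$ be the union of the resulting intervals that correspond to $J$, together with their reflections at $0$ in model (C).

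A *window* consists of such a set $\mathcal I$ and an integer $q'$ with $|q'-q|\le L$. There are $\lesssim1$ windows. For a given window define
$$P=1_{\mathcal I}(H),\qquad T_E=\sum_{\mu\in\operatorname{spec}H}\frac{\eta_0^2}{(\mu-E)^2+\eta_0^2},\qquad T=\sum_{E\in\partial\mathcal I}T_E,$$
$$\mathcal O_t=\{T\le t,\ \operatorname{tr}P=q'\},\qquad 0<t<\tfrac12 .$$
Here $\operatorname{tr}$ denotes the trace over the first $N$ coordinates. In model (C) the matrix $P$ is block diagonal, and we extend $Q$ by zero. On $\{T<1/2\}$ the spectrum has distance at least $\eta_0$ from $\partial\mathcal I$. Thus $P$ is a smooth function of $H$ there, and $\operatorname{tr}P$ is locally constant.

**Lemma 2.2.** *W.o.p. there are two windows with $H\in\mathcal O_{1/8}$ whose projections satisfy $P_-\le P_J\le P_+$ on $\mathbb R^N$. With probability $1-o(1)$ there is a window with $H\in\mathcal O_{1/8}$ and $P=P_J$ on $\mathbb R^N$.*

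**Proof.** Let $I$ be an interval of length $N^{-1-\varepsilon^2/2}$ with endpoint $\mu_k$, where $k\le(1-c)N'$ is a boundary index. By (F1) with $\delta=\varepsilon^2/4$,
$$\frac1{|I|}\int_IT_E\,dE\le\frac{C\eta_0}{|I|}\sum_\mu\frac{N^{-2}}{(\mu-\mu_k)^2+N^{-2}}\le CN^{-\varepsilon^2/4},$$
and $I$ contains at most $CN^\delta$ eigenvalues. Since $|\partial_E\log T_E|\le1/\eta_0$, the interval contains a point $E\in\eta_0\mathbb Z$ with $T_E=o(1)$. Choosing $I$ on the appropriate side of each $\mu_k$ gives $P_\pm$. By (F3), the interval to the left of $\mu_k$ lies in $[\mu_{k+1},\mu_k]$ with probability $1-o(1)$. $\Box$

While a window is fixed we write $q$ for $q'$. Let $G=G(z)=Q(QPQ-z)^{-1}Q$ and $s(z)=N^{-1}\operatorname{tr}G$, and define
$$\mathcal P(s)=z(1-z)s^2+\big(p_0-q_0+(1-2p_0)z\big)s+p_0(1-p_0).$$
Completing the square gives
$$\mathcal P(s)=z(1-z)\Big\{(s-s_*(z))^2-\frac{(z-r_-)(z-r_+)}{4z^2(1-z)^2}\Big\}, \tag{2.2}$$
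where $s_*$ is a real rational function with poles at most at $0$ and $1$. One root $m(z)$ of $\mathcal P$ is the Stieltjes transform of
$$\rho(x)\,dx+(p_0-q_0)_+\delta_0+(p_0+q_0-1)_+\delta_1.$$
We denote the other root by $\tilde m(z)$.

For a smooth function $\varphi$ of finitely many values $s(z')$ and their conjugates $s(\bar z')$, put
$$\mathcal L\varphi=\Big\{\mathcal P(s(z))+\frac{z(1-z)s'(z)+(1-2z)s(z)-p_0}{N}\Big\}\varphi+\mathcal V\varphi. \tag{2.3}$$
The operator $\mathcal V$ acts through the chain rule, with
$$\mathcal Vs(z')=\frac2{N^3}\sum_\lambda\frac{\lambda(1-\lambda)}{(\lambda-z)(\lambda-z')^2},$$
where $\lambda$ runs over the eigenvalues of $QPQ$. The loop equation of the ensemble (1.1) is $\mathbb E\mathcal L\varphi=0$.

A *cutoff* is a smooth function $0\le\Theta\le1$ of the spectrum of $H$ that is supported in some $\mathcal O_t$. We require it to be locally a function, with derivatives $\lesssim1$, of the variables $T_E$, where $E$ runs over the endpoints of all windows. The following result is proved in the Appendix and does not require (2.1).

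**Proposition 2.3.** *Fix $c_0>0$ and a window. Let $1/N\le\eta\le1$, and let $z=z_1,z_2,\dots,z_r$ satisfy $\operatorname{Re}z_l\in[c_0,1-c_0]$ and $|\operatorname{Im}z_l|\asymp\eta$. Then $s(z_l)\lesssim1$ w.o.p. on each $\mathcal O_t$.*

*Let $\varphi$ be a smooth function of $s(z_1),\dots,s(z_r)$ whose real derivatives of each order $k\ge0$ are bounded by $C_k(N\eta)^k\Upsilon$. Here $\Upsilon$ is a function of the same variables that is bounded by a power of $N$. Then, for every cutoff $\Theta$ and every $D$,*
$$\mathbb E[\Theta\,\mathcal L\varphi]\lesssim\frac1{N\sqrt\eta}\,\mathbb E[\Upsilon1_{\operatorname{supp}\Theta}]+N^{-D}. \tag{2.4}$$

*The factor $1/(N\sqrt\eta)$ can be replaced by $N^{-3/4}$ if $\eta=N^{-2/3}$ and, w.o.p. on each $\mathcal O_t$,*
$$\operatorname{Im}s(\operatorname{Re}z_l+\mathrm iy)\lesssim\sqrt y\qquad(\eta\le y\le N^{-1/2},\ l\le r). \tag{2.5}$$

**Proof of Theorem 2.1.** Choose $c_0$ with $[r_-,r_+]\subset[3c_0,1-3c_0]$. In Steps 1 and 2 the window is fixed, and all statements hold w.o.p. on each $\mathcal O_t$.

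*Step 1: the local law.* Let $z=x+\mathrm i\eta$ with $x\in[c_0,1-c_0]$ and $1/N\le\eta\le\eta_1$, where $\eta_1$ is a large constant. Put $\kappa=|m-\tilde m|$. By (2.2), $\kappa\asymp\min_\pm|z-r_\pm|^{1/2}$ and $\operatorname{Im}m\le C\kappa$. We claim that
$$|s-m|\notin[\delta,2\delta] \tag{2.6}$$
whenever
$$\frac1{8N\eta}\le\delta\le\frac\kappa6,\qquad \mathfrak r:=\frac{\operatorname{Im}m+\sqrt\eta}{N\eta\,\delta\kappa}+\frac1{N\eta\kappa}\le L^{-C_0},$$
with a sufficiently large constant $C_0$.

Choose closed intervals $[1,2]=I_0\subset I_1\subset\dots\subset[\frac12,3]$, each in the interior of the next, and levels $t=t_0<t_1<\dots<\frac12$. Let
$$A_l=\mathcal O_{t_l}\cap\{|s-m|/\delta\in I_l\}.$$
Take a smooth $0\le\chi\le1$ that equals $1$ on $I_l$ and is supported in $I_{l+1}$. Take a cutoff that equals $1$ on $\mathcal O_{t_l}$ and is supported in $\mathcal O_{t_{l+1}}$. We apply (2.4) to
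$$\varphi=\chi(|s-m|/\delta)/\mathcal P(s).$$
On its support $|\mathcal P(s)|\asymp\delta\kappa$, so we may take $\Upsilon=1/(\delta\kappa)$ there and $\Upsilon=0$ elsewhere. Moreover,
$$1+|s'|\le C\,\frac{\operatorname{Im}s}\eta,\qquad |\mathcal Vs(z)|+|\mathcal Vs(\bar z)|\le\frac{C\operatorname{Im}s}{(N\eta)^2},\qquad \operatorname{Im}s\le\operatorname{Im}m+3\delta .$$
It follows that
$$\mathbb P(A_l)\le L^C\mathfrak r\,\mathbb P(A_{l+1})+N^{-D}\le L^{-1}\mathbb P(A_{l+1})+N^{-D}.$$
Iterating $\lceil D/\varepsilon\rceil$ times proves (2.6).

Let $B=L^{C_0+1}$, and use (2.6) for dyadic $\delta$ and a fine net of points $z$. Where $N\eta\kappa\ge100B$, the quantity $|s-m|$ avoids the interval $[2B/(N\eta),\kappa/8]$. At $\eta=\eta_1$ it is smaller than $\kappa/8$, because $s-m=O(\eta^{-2})$ and $\kappa\asymp\eta^{-1}$ as $\eta\to\infty$. By continuity, $|s-m|\le2B/(N\eta)$ down to the largest height at which $N\eta\kappa=100B$.

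Below that height, $\eta\operatorname{Im}s$ and $\eta\operatorname{Im}m$ are at most $CB/N$, since both increase with $\eta$. Integrating $|s'|\le\operatorname{Im}s/\eta$ and the same bound for $m$ gives
$$s(x+\mathrm i\eta)-m(x+\mathrm i\eta)\lesssim\frac1{N\eta}\qquad(0<\eta\le\eta_1). \tag{2.7}$$

*Step 2: location of the eigenvalues.* Let $\eta=N^{-2/3}$, and let $x\in[c_0,1-c_0]$ have distance at least $B^3\eta$ from $[r_-,r_+]$. Then $\operatorname{Im}m\le C\eta/\kappa$, and $\mathfrak r\le CB^{-3/2}$ for every $\delta\ge1/(8N\eta)$. By (2.6), $\operatorname{Im}s<1/(2N\eta)$. Hence no eigenvalue lies within distance $\eta$ of $x$.

To count the eigenvalues in $[0,c_0]$ and $[1-c_0,1]$, join $Q$ to a uniformly distributed projection $Q'$. The path can be chosen independent of $H$ and of bounded length in operator norm. We have just shown that $[c_0,2c_0]$ and $[1-2c_0,1-c_0]$ contain no eigenvalues, with a probability bound that is uniform in the projection. Apply this at boundedly many points of the path. By Weyl's inequality the two counts are the same for $Q$ and $Q'$.

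For $Q'$ the eigenvalues have density (1.1). By Theorem 2.1 of Dette and Nagel (2009), they are within any fixed distance of the $x_k$ outside an event of exponentially small probability. The roots satisfy $x_1=r_-+o(1)$ and $x_n=r_++o(1)$ [Moak, Saff and Varga (1979)]. Thus only the trivial eigenvalues lie outside $[c_0,1-c_0]$.

The Helffer–Sjöstrand formula converts (2.7) into a bound for counts in intervals [see Erdős, Yau and Yin (2012)]. Altogether,
$$\max_k\operatorname{dist}(\lambda_k,[r_-,r_+])\lesssim N^{-2/3},\qquad \sup_x\Big|\#\{k:\lambda_k\le x\}-N\int_0^x\rho\Big|\lesssim1. \tag{2.8}$$

*Step 3: removal of the window.* Take $P_\pm$ from Lemma 2.2. Changing $q$ by at most $L$ changes $r_\pm$ and $\int_0^x\rho$ by $O(L/N)$. The second bound in (2.8) therefore passes to $P_J$ by the rank inequality.

If $p<q$, the lower bound for $\lambda_1$ follows from $QP_JQ\ge QP_-Q$. If $p>q$, let $q_+$ be the rank of $P_+$ on $\mathbb R^N$. Then $QP_+Q$ has exactly $p-q_+$ eigenvalues below $r_--L^CN^{-2/3}$. The matrix $QP_JQ$ has at most $q_+-q$ more, so it has only its $p-q$ trivial zeros there. The same argument for the complementary projections bounds $\lambda_n$. Hence (2.8) holds w.o.p. for $P_J$.

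*Step 4: the roots.* The polynomial
$$\phi(z)=z^{(p-q)_+}(1-z)^{(p+q-N)_+}P_n^{(a,b)}(1-2z)$$
has degree $p$. By Jacobi's differential equation,
$$z(1-z)\phi''+\big(q-p+1-(N-2p+2)z\big)\phi'+p(N-p+1)\phi=0.$$
Consequently $s_0=-\phi'/(N\phi)$ satisfies $|\mathcal P(s_0)|\le C\operatorname{Im}s_0/(N\eta)$ wherever $s_0$ is bounded. This gives (2.6) for $s_0$ deterministically, under the same conditions. The arguments above and the theorem of Moak, Saff and Varga now give (2.8) for the $x_k$.

The density $\rho$ vanishes like a square root at $r_\pm$. By (2.8), both $\lambda_k$ and $x_k$ are therefore within $L^CN^{-2/3}\min(k,n+1-k)^{-1/3}$ of the point $x\in[r_-,r_+]$ with $N\int_0^x\rho=k$. Since $\varepsilon$ is arbitrary, the theorem follows. $\Box$

## 3. Local spectral properties

We normalize the $\mathrm{Sine}_1$ process to have intensity $1/\pi$. By the Airy point process we mean the soft edge limit of the Gaussian orthogonal ensemble. Its largest point has the Tracy–Widom distribution $F_1$.

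**Theorem 3.1.** *In both models the following statements hold for every sequence of projections $Q$.*

*(i) If $x=x_N\in[r_-+c,r_+-c]$, the point process $\{\pi N\rho(x)(\lambda_k-x)\}_k$ converges in distribution, in the vague topology, to $\mathrm{Sine}_1$.*

*(ii) Assume (2.1) and put*
$$\sigma_\pm=\Big(\frac{4r_\pm^2(1-r_\pm)^2}{N^2(r_+-r_-)}\Big)^{1/3}.$$
*For fixed $k$, each of the vectors*
$$\Big(\frac{\lambda_{n+1-j}-r_+}{\sigma_+}\Big)_{j\le k},\qquad\Big(\frac{r_--\lambda_j}{\sigma_-}\Big)_{j\le k}$$
*converges in distribution to the $k$ largest points of the Airy point process.*

In particular, the powers of $N$ in Theorem 2.1 cannot be improved in the bulk or at the edge.

**Proof.** We use the case $\beta=1$ of the two convergence criteria in Section 1.1 of Bourgade and Huang (2026). Let $\hat s(w)$ be the Stieltjes transform $\sum_k(y_k-w)^{-1}$ of a random configuration of at most $N$ points, plus a real constant. Suppose that for every $r\ge1$, locally uniformly in $w_1,\dots,w_r\in\mathbb C\setminus\mathbb R$,
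$$\mathbb E\Big[\big(\hat s'(w_1)+\hat s(w_1)^2-h(w_1)\big)\prod_{l\ge2}\hat s(w_l)+2\sum_{l\ge2}\partial_{w_l}\frac{\hat s(w_1)-\hat s(w_l)}{w_1-w_l}\prod_{l'\ne1,l}\hat s(w_{l'})\Big]\to0. \tag{3.1}$$
Then the configuration converges vaguely in distribution. The limit is $\mathrm{Sine}_1$ if $h=-1$, and it is the Airy point process if $h(w)=w$.

*Step 1: a partition of unity.* Let $0\le\theta\le1$ be smooth, equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$. Enumerate the windows with $q'=q$, and put $\theta_j=\theta(T)1\{P=P_J\text{ on }\mathbb R^N\}$ for the $j$th window. The indicator is locally constant on $\{T<\frac12\}$, so the functions
$$\Theta_j=\theta_j\prod_{i<j}(1-\theta_i)$$
are cutoffs. Their sum $\Theta$ is at most $1$, and by Lemma 2.2 it equals $1$ with probability $1-o(1)$. The measure $\tilde{\mathbb P}$ with density $\Theta/\mathbb E\Theta$ is thus within $o(1)$ of $\mathbb P$ in total variation. We can sum (2.4) over $j$ at the cost of a factor $L^C$.

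*Step 2: the loop equations.* In case (i) let $\sigma=1/(\pi N\rho(x))$ and $h=-1$. In case (ii) let $x=r_\pm$, $\sigma=\pm\sigma_\pm$ and $h(w)=w$. Put
$$z_l=x+\sigma w_l,\qquad \hat s(w)=N\sigma\big(s(x+\sigma w)-s_*(x)\big),\qquad \varphi=\prod_{l\ge2}\hat s(w_l).$$
The poles of $\hat s$ are the rescaled eigenvalues. We have $\hat s(w_l)\lesssim1$ w.o.p. on the support of $\Theta$. This follows from Proposition 2.3 in the bulk and from (2.7) at the edge. At the edge, (2.7) also gives (2.5).

Multiply (2.3) by $(N\sigma)^2/(z(1-z))$, and use (2.2) together with
$$\frac{\lambda(1-\lambda)}{\lambda-z}=\frac{z(1-z)}{\lambda-z}+1-z-\lambda .$$
The result is the integrand of (3.1), up to an error of at most $L^{Cr}N\sigma^2$. By Proposition 2.3 its expectation under $\tilde{\mathbb P}$ is at most $L^{Cr}N^{-1/2}$ in the bulk and $L^{Cr}N^{2/3-3/4}$ at the edge.

For any $r_0$ we can therefore choose $\varepsilon$ so that (3.1) holds under $\tilde{\mathbb P}$ for all $r\le r_0$. Let $r_0$ and the compact set of arguments increase slowly with $N$. This gives a single sequence of measures, asymptotically equal to $\mathbb P$ in total variation, under which (3.1) holds for every $r$. We obtain (i), and vague convergence in (ii).

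*Step 3: tightness of the extreme eigenvalue.* We use a moment argument of the type given by Bourgade, Mody and Pain (2022). Consider $r_+$, the other edge being symmetric, and fix a small $\varepsilon$. Let $\sigma=\sigma_+$ and $z=r_++\sigma(K+\mathrm i)$ with $1\le K\lesssim1$. Put
$$S=N\sigma(s(z)-s_*(z)),\qquad I=N\sigma\operatorname{Im}s(z),\qquad U=\frac{(N\sigma)^2\mathcal P(s(z))}{z(1-z)}=S^2-S_0^2 .$$
By (2.2), $|S_0|\asymp\sqrt K$ and $|\operatorname{Im}S_0|\le C/\sqrt K$. The distance from $S$ to the nearer of $\pm S_0$ is at most $\min(|U|^{1/2},|U|/|S_0|)$. Since $I=\operatorname{Im}S+O(N^{-1/3})$, it follows that
$$I\le\frac{C(1+|U|)}{\sqrt K},\qquad I\le C(1+|U|)^{1/2},\qquad I|S|\le C(1+|U|).$$

Apply Proposition 2.3, with the factor $N^{-3/4}$, to $\varphi=U\bar U^2$. We have $N\sigma^2|s'|\le I$ and $(N\sigma)^3|\mathcal Vs|\le CI$. Therefore
$$\tilde{\mathbb E}|U|^4\le C\,\tilde{\mathbb E}(1+|U|)^{7/2}+o(1),$$
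and $\tilde{\mathbb E}|U|^4$ is bounded uniformly in $K$. An eigenvalue in $r_++\sigma[K,K+1]$ forces $I\ge1/2$, which has probability at most $CK^{-2}$. Summing over integers $K\ge K_0$ and using (2.8), we obtain
$$\mathbb P(\lambda_n>r_++K_0\sigma)\le C/K_0+o(1).$$
Together with vague convergence, this proves (ii). $\Box$

## 4. Applications to principal components and related models

All the estimates are uniform in $Q$. The theorems therefore remain true when $Q$ is random and independent of $H$. This gives the null distribution for a comparison of the principal components of two samples with identity covariance.

**Theorem 4.1.** *Let $X$ and $X'$ be independent data matrices with $N$ rows, as in model (C), possibly with different entry distributions. Take the span of the first $q$ principal components of $X$ and the span of the first $p$ principal components of $X'$. Assume that $p,q\ge cN$, $q\le(1-c)N'$, $|p-q|\ge cN$ and $p+q\le(1-c)N$. Then the squared cosines of the principal angles satisfy Theorems 2.1 and 3.1. In particular, the smallest angle $\theta_{\min}$ satisfies*
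$$\mathbb P\big(\cos^2\theta_{\min}\le r_++\sigma_+x\big)\to F_1(x).$$

**Proof.** Condition on $X'$, and let $Q$ be the projection on its first $p$ principal components. $\Box$

**Example 4.2.** Let $X_1$ and $X_2$ be independent $n\times n_1$ and $n\times n_2$ matrices with entries as in Section 2. Suppose that $n/n_1$ and $n/n_2$ have limits in $(0,1)$. Take $X=(X_1,X_2)^T$ and $J=\{1,\dots,n\}$, and let $Q$ project on the first $n_1$ coordinates. The $F$-matrix $(X_1X_1^T/n_1)(X_2X_2^T/n_2)^{-1}$ then has the eigenvalues $\lambda_k^F=n_2\lambda_k/(n_1(1-\lambda_k))$. By the Borel–Cantelli lemma, almost surely for large $n$ and all $k$,
$$\Big|\lambda_k^F-\frac{n_2x_k}{n_1(1-x_k)}\Big|\le\frac{n^{-2/3+\varepsilon}}{\min(k,n+1-k)^{1/3}},$$
where the $x_k$ are the roots of $P_n^{(n_1-n,\,n_2-n)}(1-2x)$. This is the special case in which the cut lies in a macroscopic spectral gap.

**Example 4.3.** Consider free fermions with a Wigner matrix as one-body Hamiltonian, in the state with the levels $J$ occupied. The entanglement entropy of $p$ sites is $\sum_kh(\lambda_k)$, where $h(x)=-x\log x-(1-x)\log(1-x)$ [see Pastur and Slavin (2024) for invariant ensembles]. Under (2.1), Theorem 2.1 shows that it equals $\sum_kh(x_k)+O(N^\varepsilon)$ w.o.p.

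## 5. Appendix: auxiliary results

Throughout, a window is fixed and $\operatorname{Re}z\in[c_0,1-c_0]$, where $c_0>0$ is arbitrary. Pointwise estimates are made on $\mathcal O_t$. We discard the negligible event on which (F1) or (F2) fails with $\delta=\varepsilon^2/4$, or on which some $|X_{ij}|$ exceeds $L$.

Let $\Pi$ be the projection on the first $N$ coordinates, and let $\tau=N^{-1}\operatorname{tr}$. For $i,j\le N$ put $A_{ij}=e_ie_j^T-e_je_i^T$, and let $d_{ij}$ be the derivative in the direction $[A_{ij},H]$. It annihilates scalar functions of the spectrum, and
$$d_{ij}f(H)=[A_{ij},f(H)],\qquad d_{ij}G=-G[A_{ij},P]G.$$
For a complex matrix function $Y=\Pi Y\Pi$ of $H$ define
$$\mathcal DY=\frac1N\sum_{i,j}d_{ij}Y_{ij},\qquad \nabla_Y=\frac1N\sum_{i,j}Y_{ij}d_{ij},\qquad Z=[Y-Y^T,H].$$
Then $\mathcal D(\Phi Y)=\Phi\,\mathcal DY+\nabla_Y\Phi$ for scalar $\Phi$. A term $BA_{ij}B'$ in $d_{ij}Y$ contributes to $N\mathcal DY$ the amount
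$$\operatorname{tr}B\operatorname{tr}B'-\sum_{i,j\le N}B_{ij}B'_{ij}. \tag{5.1}$$

We index the independent entries $h_\alpha$ of $H$ by pairs $\alpha=(i,j)$ with $i\le j$. We write $\partial_\alpha=\partial/\partial h_\alpha$ and $\Delta_\alpha=\partial_\alpha H$. The *segments* of $H$ are obtained by multiplying one entry $h_\alpha$ by a number in $[0,1]$.

**Lemma A.1.** *Let $Y$ be smooth, with each derivative bounded by a power of $N+\|H\|$. Suppose that for each $k$, w.o.p., $|\partial_\alpha^kZ_\alpha|\le N^{C'+k/4}$ on the segments of $H$, where $C'$ does not depend on $k$. Then there are bounded deterministic numbers $c_\alpha$ such that, for every $D$ and sufficiently large $K$,*
$$|\mathbb E\mathcal DY|\le\frac1N\sum_i\mathbb E|\partial_{ii}Z_{ii}|+N^{-3/2}\Big|\sum_\alpha c_\alpha\mathbb E\partial_\alpha^2Z_\alpha\Big|+C_K\sum_{k=3}^KN^{-\frac{k+1}2}\sum_\alpha\mathbb E|\partial_\alpha^kZ_\alpha|+N^{-D}.$$
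*The first sum is absent in model (C).*

**Proof.** The vector fields $[A_{ij},H]$ generate rotations and have divergence zero. Hence $\sum_\alpha\partial_\alpha Z_\alpha=N\mathcal DY$. The trace of $HZ$ vanishes, that is,
$$\sum_{i<j}h_{ij}Z_{ij}+\frac12\sum_ih_{ii}Z_{ii}=0.$$
Take expectations and apply the cumulant expansion to each $\mathbb Eh_\alpha Z_\alpha$. The second cumulants give $\mathbb E\mathcal DY-(2N)^{-1}\sum_i\mathbb E\partial_{ii}Z_{ii}$. The higher cumulants give the other two sums. The remainder for one entry is at most
$$C_KN^{-(K+2)/2}\,\mathbb E\big[(1+|X_\alpha|^{K+2})\sup|\partial_\alpha^{K+1}Z_\alpha|\big],$$
where the supremum is over the corresponding segment. The sum of the remainders is at most $N^{-D}$ for large $K$. $\Box$

We now describe the quantities that arise from the derivatives $\partial_\alpha$. Let $\mathcal C$ be the boundary of $\mathcal I+\mathrm i[-1,1]$. For $w\in\mathcal C$ put
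$$y(w)=\max(|\operatorname{Im}w|,1/N),\qquad g_w=\sqrt{y(w)}\,R(w).$$
Since $P=-(2\pi\mathrm i)^{-1}\oint_{\mathcal C}R(w)\,dw$, we have
$$\partial_\alpha P=\int_{\mathcal C}g_w\Delta_\alpha g_w\,d\nu(w),\qquad \partial_\alpha G=-G(\partial_\alpha P)G,\qquad \partial_\alpha g_w=-g_w\Delta_\alpha R(w)=-R(w)\Delta_\alpha g_w. \tag{5.2}$$
Here $d\nu=dw/(2\pi\mathrm i\,y(w))$ has total variation $O(\log N)$.

We say that $g_w$ has *scale* $y(w)$ and that $I$ and $H$ have scale $1$. The letters $f,f'$ denote one of these matrices, possibly multiplied by $P$, and $y,y'$ denote their scales.

Fix a deterministic set $\mathcal U$ of $O(N)$ real vectors of norm at most $1$ that contains all the $e_i$ and is invariant under $Q$. For $u,v\in\mathcal U$ write $\langle B\rangle=u^TBv$. A *link* is one of the numbers
$$\langle f'Gf\rangle,\qquad\langle f'f\rangle,\qquad\langle R(w)\rangle .$$
The first two have scales $(y',y)$, and the third has scales $(y(w),y(w))$. The last two kinds are called *free*. All factors are symmetric matrices, so a link can be read in either direction.

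Let $V=\sum_{E\in\partial\mathcal I}((H-E)^2+N^{-2})^{-1/2}$. This matrix commutes with $H$ and $\Pi$. Summing (F1) over dyadic scales gives $u^TVu\le N^{\varepsilon^2}$. On $\mathcal O_t$ we have $|R(w)|\le CN^{\varepsilon^2}V$ and $\|R(w)\|\le N^{\varepsilon^2}/y(w)$. Factoring out $V^{1/2}$ on both sides shows that, up to factors $N^{C\varepsilon^2}$,
$$\|f\|\le y^{-1/2},\qquad\|fu\|\le1,\qquad|\langle R(w)\rangle|\le1,\qquad|\langle f'f\rangle|+|\langle f'\Pi f\rangle|\le\sqrt{y'/y}. \tag{5.3}$$

For parameters $N^{-1/2}\le\Psi\le\Lambda\le1$ define
$$\omega(y)=\max(\sqrt y,\Lambda),\qquad\vartheta(y',y)=\min\Big(\frac{\omega(y')}{\omega(y)},\frac{\omega(y)}{\omega(y')}\Big).$$
These weights satisfy $\vartheta(y',y_1)\vartheta(y_1,y)\le\vartheta(y',y)$ and $\vartheta\ge\Lambda$. They also satisfy $\vartheta(y',y)\ge\sqrt{y'/y}$ for $y'\le y$. We abbreviate $\mathcal P=\mathcal P(s(z))$ and call $H$ *regular* at $z$ if, for all $f,f',u,v$,
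$$|\mathcal P|\le4/L,\qquad\langle f'Gf\rangle\lesssim\vartheta(y',y),\qquad\|Gfv\|\lesssim\sqrt N\,\Psi . \tag{5.4}$$
Regularity at $z$ and at $\bar z$ are equivalent. We shall use the fields
$$Y=\zeta\xi^T,\qquad\zeta=Gfv,\qquad\xi=\Pi f'u. \tag{5.5}$$

**Lemma A.2.** *Suppose that $H$ is regular at the spectral parameters involved. Let $\ell$ be a link with scales $(y',y)$, let $\alpha=(i,j)$ and let $k\ge0$.*

*(a) The derivative $\partial_\alpha^k\ell$ is an integral, of total mass $\lesssim1$, of products of $k+1$ links with scales $(y',y_1),(y_1,y_2),\dots,(y_k,y)$. The two vectors at each junction are $e_i$ and $e_j$. In particular, $\partial_\alpha^k\ell\lesssim\vartheta(y',y)$.*

*(b) Suppose that $y'=1$, that the left vector is $e_i$ or $e_j$, and that the right vector is fixed. Then $|\partial_\alpha^k\ell|\le r_i+r_j$ for a vector $r$ with*
$$\|r\|\lesssim\sqrt N\big(\Psi+\Lambda^2/\omega(y)\big).$$
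*If $\ell$ is free, one can take $\|r\|\lesssim1$.*

*(c) For every field of the form (5.5), $\nabla_Y\ell\lesssim\Psi\,\vartheta(y',y)$.*

**Proof.** (a) Write the factors $P$ on the inner side of $f'$ and $f$, and use (5.2). When differentiating $g_w$, place the factor $R(w)$ next to the outer vector. Each derivative then inserts one $\Delta_\alpha$ and splits a link into two links with matching inner scales. Every link is $\lesssim\vartheta$ by (5.3) and (5.4).

(b) In one of the products from (a), the first $k$ links contribute $\lesssim\omega(y_k)$, where $y_0=1$. Regard the last link as a vector indexed by its left coordinate. By (5.3) and (5.4) its norm is
$$\lesssim\sqrt N\min\big(\Psi/\sqrt{y_k},\ \vartheta(y_k,y)\big).$$
If $\sqrt{y_k}\ge\Lambda$, the first bound gives $\sqrt N\Psi$ for the product. Otherwise the second gives $\sqrt N\Lambda^2/\omega(y)$. For free links the two contributions are $\lesssim\sqrt{y_k}$ and $\lesssim1/\sqrt{y_k}$.

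(c) The operator $\nabla_Y$ differentiates along $[A,H]$, where $A=(\zeta\xi^T-\xi\zeta^T)/N$ has norm $\lesssim\Psi/\sqrt N$. Let $\ell=u_1^Tf_1Gf_2v_1$. Differentiating $f_1$ gives
$$u_1^TA(f_1Gf_2v_1)-(f_1u_1)^TA(Gf_2v_1).$$
The coordinates of $f_1Gf_2v_1$ are links, so its norm is $\lesssim\sqrt N\vartheta$. Both terms are therefore $\lesssim\Psi\vartheta$. The factor $f_2$ and free links are treated in the same way.

Differentiating $G$ gives terms $N^{-1}(\zeta^T\zeta_1)(\xi^T\zeta_2)$, where $\zeta_1$ and $\zeta_2$ have the form $Gfv$ or $PGfv$. The first scalar product is $\lesssim N\Psi^2$ and the second is a link. These terms are $\lesssim\Psi^2\le\Psi\vartheta$. $\Box$

Part (a) also verifies the hypotheses of Lemma A.1 in all our applications. The polynomial bounds are immediate on $\mathcal O_t$. For the bound on segments it suffices that the links are $\lesssim1$ on the part of each segment that meets the support of the field. For free links this follows from the resolvent identity, since (F1) is stable when one entry changes by $L/\sqrt N$. For the other links it is imposed by the support in Lemma A.4.

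In the applications after Lemma A.4 we argue as follows. The function $T$ varies by $o(1)$ along a segment, so a segment that meets $\mathcal O_t$ lies in $\mathcal O_{t'}$ for any $t'>t$. The links are then w.o.p. $\lesssim1$ at $H$. By (5.2), their derivatives are at most $C\log N$ times the square of their maximum, so they remain $\lesssim1$ on the segment.

A *test function with weight $\Upsilon$* is a smooth function $\Phi$, supported in some $\mathcal O_t$ and satisfying the growth conditions just discussed, such that w.o.p. on its support

- $H$ is regular at $z$;
- $\partial_\alpha^k\Phi\lesssim\Upsilon$ for every $\alpha$ and $k\ge0$;
- $\nabla_Y\Phi\lesssim\Psi\Upsilon$ for all fields (5.5).

By Lemma A.2, multiplication by links, by averages of links, or by smooth functions of these with bounded derivatives preserves this class. We write $A\simeq B$ *with accuracy $\delta$* if
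$$\mathbb E\,\Phi(A-B)\lesssim\delta\,\mathbb E\Upsilon+N^{-D}$$
for all test functions and all $D$.

Put $\tilde s=\tau(PG)=p_0+zs$ and
$$\Gamma_0=1-\tilde s,\qquad\Gamma_1=1-\tilde s+s,\qquad\Gamma=\Gamma_0(I-P)+\Gamma_1P.$$
Then
$$\mathcal P=\Gamma_1\tilde s-q_0s=\Gamma_0(\tilde s-s)+(1-q_0)s. \tag{5.6}$$
If $|\mathcal P|\le4/L$, the numbers $s$, $\tilde s$, $1/\Gamma_0$ and $1/\Gamma_1$ are bounded. This is clear for $|\operatorname{Im}z|\ge10$. Otherwise the quadratic equation forces $|s|\asymp1$, and (5.6) applies. Rational functions of $s$ and $\tilde s$ appearing below are extended outside this range to smooth functions with bounded derivatives.

**Lemma A.3.** *Let $\hat f=f'\Gamma^{-1}$. With accuracy $\Psi+\Lambda^2/\omega(y)$,*
$$\langle f'Gf\rangle\simeq s\langle\hat f\Pi f\rangle-\tau(Gf)\langle\hat f\Pi\rangle+\tau(\hat f)\langle Gf\rangle. \tag{5.7}$$
*With accuracy $\Psi+\Lambda^2$,*
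$$\langle f'G\rangle\simeq\tau(\hat f)\langle G\rangle,\qquad\langle G\rangle\simeq\frac{s\Gamma_1}{p_0\Gamma_1-\mathcal P}\langle Q\rangle,\qquad\mathcal P\simeq0. \tag{5.8}$$

**Proof.** For the field (5.5), rule (5.1) gives
$$\mathcal DY=-\langle f'\Gamma Gf\rangle+s\langle f'\Pi f\rangle-\tau(Gf)\langle f'\Pi\rangle+\tau(f')\langle Gf\rangle+\mathcal R. \tag{5.9}$$
Here $N\mathcal R$ is a signed sum of
$$\zeta^TPG\xi,\quad\zeta^TGP\xi,\quad v^TfG\xi,\quad v^TGf\xi,\quad\zeta^Tf'\Pi u,\quad\zeta^T\xi .$$
Each of these pairs a vector of norm $\lesssim\sqrt N\Psi$ with a vector of norm $\lesssim\sqrt N$. Hence $\mathcal R\lesssim\Psi$.

The entry $Z_{ij}$ is a signed sum of four products. Each has one factor that is a coordinate of $\zeta$ or $H\zeta$, and one that is a coordinate of $H\xi$ or $\xi$. The first factor is a link with scales $(1,y)$. The second is zero or a free link with left scale $1$, because $H\Pi=(I-\Pi)H$ in model (C). Lemma A.2(b) and the Cauchy–Schwarz inequality give, for all $k\ge0$,
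$$N^{-3/2}\sum_\alpha|\partial_\alpha^kZ_\alpha|\lesssim\Psi+\frac{\Lambda^2}{\omega(y)},\qquad\frac1N\sum_i|\partial_{ii}^kZ_{ii}|\lesssim N^{-1/2}.$$
Lemma A.1, applied to $\Phi Y$, now shows that $\mathcal DY\simeq0$ with the stated accuracy.

The matrix $\hat f$ is a linear combination of $f'$ and $f'P$, whose coefficients can be absorbed into $\Phi$. This proves (5.7), and $f=I$ gives the first relation in (5.8). Next take $f'=P$ and $f=I$ in (5.9), and replace $u$ by $Qu$. Since $QPG=Q+zG$, we obtain
$$(q_0-z\Gamma_1)\langle G\rangle\simeq\Gamma_1\langle Q\rangle.$$
The identity $s(q_0-z\Gamma_1)=p_0\Gamma_1-\mathcal P$ gives the second relation. For the third, keep $f'=P$ and $f=I$, and average (5.9) over $u=v=e_i$ with $i\le N$. $\Box$

**Lemma A.4.** *There is a constant $C_1$ with the following property. Put*
$$\Psi=(N\min(\operatorname{Im}z,1))^{-1/2},\qquad\Lambda=L^{C_1}\Psi,\qquad\eta_*=L^{4C_1}/N.$$
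*Then, w.o.p. on each $\mathcal O_t$, the matrix $H$ is regular at all $z$ with $\eta_*\le\operatorname{Im}z\le N^2$.*

**Proof.** Fix $z$. Let $(F_l)$ be the family consisting of $L\mathcal P$ and of the normalized links
$$\frac{\langle f'Gf\rangle}{L^{e}\,\vartheta(y',y)}.$$
Here $e-1$ is the number of factors among $f',f$ that differ from $I$, and the contour parameters run over an $N^{-10}$-net. The family has polynomial size. With $d=\lceil\log^2N\rceil$ put
$$W=\Big(\sum_l|F_l|^{2d}\Big)^{1/(2d)}=(1+o(1))\max_l|F_l| .$$
If $W\le3$, then $H$ is regular. Indeed, the link bounds extend from the net by continuity, and
$$\|Gfv\|^2=\frac{\operatorname{Im}(v^T\bar fGfv)}{\operatorname{Im}z}.$$
By Lemma A.2 and (5.6) we then have $\partial_\alpha^kF_l\lesssim1$ and $\nabla_YF_l\lesssim\Psi$, and the same holds for $\bar F_l$. The exponents in these bounds and in Lemma A.3 do not depend on $C_1$.

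Let $0\le\chi\le1$ be smooth and supported in $[\frac12,3]$. Let $\Theta$ be a fixed smooth function of $T$, multiplied by $1\{\operatorname{tr}P=q\}$, that is a cutoff. Denote the support of $\Theta\chi(W)$ by $\mathcal S$, and define
$$\Phi_l=\Theta\,\chi(W)\,\bar F_l\,|F_l|^{2d-2}W^{-2d}.$$
These are test functions with weights $\Upsilon_l=1_{\mathcal S}(|F_l|/W)^{2d-\log N}$. Hölder's inequality gives $\sum_l\Upsilon_l\le C1_{\mathcal S}$. Moreover, $\sum_lF_l\Phi_l=\Theta\chi(W)$.

We estimate each $\mathbb EF_l\Phi_l$ by Lemma A.3, reading the link so that $y'\le y$. For $e=3$ use (5.7). For $e=2$, with $f=I$, use the first relation in (5.8), and for $e=1$ use the second. In every case the links containing $G$ on the right-hand side have smaller $e$. By (5.3), the right-hand side is at most $N^{C\varepsilon^2}L^{e-1}\vartheta(y',y)$ on $\mathcal S$.

Since $\vartheta(y',y)\ge\Lambda/\omega(y)$, the accuracy divided by $\vartheta(y',y)$ is at most $\Psi/\Lambda+\Lambda\le2L^{-C_1}$. For $F_l=L\mathcal P$ use the last relation in (5.8). Summing over $l$ gives
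$$\mathbb E\,\Theta\chi(W)\le\big(N^{C\varepsilon^2}L^{-1}+L^{C-C_1}\big)\mathbb P(\mathcal S)+N^{-D}\le L^{-1/2}\,\mathbb P(\mathcal S)+N^{-D},$$
provided $C_1$ is large and $\varepsilon$ is small.

Iterate this inequality over nested supports, as in the proof of (2.6). It follows that $W\notin[1,2]$ w.o.p. on $\mathcal O_t$. This holds simultaneously on a fine net of points $z$, and $W$ has a Lipschitz constant in $z$ that is polynomial in $N$. At $\operatorname{Im}z=N^2$ we have $W<1$, because $\|G\|\le N^{-2}$. Hence $W\le2$ throughout the domain. $\Box$

**Lemma A.5.** *Let $B=fg$, where $f\in\{I,H,P,HP\}$ and $g\in\{I,g_w\}$. W.o.p. on $\mathcal O_t$ we have $B_{ii}-B_{jj}\lesssim N^{-1/2}$ for $i,j$ in the same block.*

**Proof.** Put $\phi(w)=R_{ii}(w)-R_{jj}(w)$. By (F1) and the spectral gap, $\phi\lesssim(Ny(w))^{-1/2}$ on the disc of radius $2y(w)/L$ about $w\in\mathcal C$. Integrating $\phi(w)$ and $w\phi(w)$ over $\mathcal C$ proves the assertion for $P$ and $HP$. For $PR(w)$ the difference of the diagonal entries is
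$$-\frac1{2\pi\mathrm i}\oint_{\mathcal C}\frac{\phi(w')-\phi(w)}{w'-w}\,dw'\lesssim(Ny(w))^{-1/2},$$
where Cauchy's estimate is used for $|w'-w|\le y(w)/L$. The other cases follow from $HR(w)=I+wR(w)$ and $H_{ii}\lesssim N^{-1/2}$. $\Box$

**Proof of Proposition 2.3.** Let $\Phi=\Theta\varphi$, and include the indicator of $\operatorname{supp}\Theta$ in $\Upsilon$. Take $Y=PG/N$. We have
$$d_{ij}(PG)=A_{ij}PG-PA_{ij}G-PGA_{ij}PG+PGPA_{ij}G.$$
Use (5.1) with $\tau(PG^2)=s+zs'$ and $\tau(PGPG)=p_0+2zs+z^2s'$. It shows that $\mathcal DY$ is the expression in braces in (2.3). The identity $[PG-GP,P]=2PGP-PG-GP$ gives $\nabla_Ys(z')=\mathcal Vs(z')$. Therefore
$$\mathcal D(\Phi Y)=\Theta\,\mathcal L\varphi,$$
and we apply Lemma A.1. For the field $Y$, the quantity $\tilde Z_\alpha=NZ_\alpha$ is a signed sum of four links $\langle PGH\rangle$ and $\langle HPG\rangle$ with vectors $e_i$ and $e_j$.

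*Step 1: bounds for the links.* Lemma A.4 gives regularity for $|\operatorname{Im}z|\ge\eta_*$. Below $\eta_*$, let $z_*=\operatorname{Re}z+\mathrm i\eta_*$. Then $\|G(z)fv\|\lesssim\|G(z_*)fv\|\lesssim\eta_*^{-1/2}$, and the resolvent identity shows that all links are still $\lesssim1$. In particular, $s(z_l)\lesssim1$.

Now suppose that (2.5) holds. Let $v_\lambda$ be a unit eigenvector of $QPQ$ with eigenvalue $\lambda\in[c_0/2,1-c_0/2]$. Then
$$|v_\lambda^Tfv|^2\le\eta_*^2\|G(\lambda+\mathrm i\eta_*)fv\|^2\lesssim1/N.$$
At the points $z'$ of height $y$ appearing in (2.5), it follows that
$$\|G(z')fv\|^2\lesssim1+\operatorname{Im}s(z')/y\lesssim y^{-1/2}.$$
Integrating $\partial_zG=G^2$ down from the height $N^{-1/2}$ changes each link by $\lesssim N^{-1/4}$. Also $\mathcal P=o(1/L)$ at the points $z_l$, by (2.7), which was derived using only (2.4). Thus $H$ is regular with $\Psi=N^{-1/4}$ and $\Lambda\lesssim\Psi$ at the $z_l$, and in discs of radius $\asymp\eta$ about them.

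*Step 2: reduction to the third cumulant.* With $\operatorname{Tr}$ denoting the full trace,
$$\partial_\alpha T_E=-\eta_0\operatorname{Im}\operatorname{Tr}\big(R(E+\mathrm i\eta_0)^2\Delta_\alpha\big),\qquad N\partial_\alpha s(z')=-\frac d{dz'}\int_{\mathcal C}\operatorname{Tr}\big(g_wG(z')g_w\Delta_\alpha\big)\,d\nu(w).$$
Apply Cauchy's formula on a circle of radius $\asymp\eta$. For $i\ne j$, both $\partial_\alpha T_E$ and $N\eta\,\partial_\alpha s(z_l)$ are then integrals of links with vectors $e_i,e_j$. The integrating measures have mass $\lesssim1$ and do not depend on $\alpha$. If $E$ belongs to another window, $\langle g_w^2\rangle$ with $w=E\pm\mathrm i\eta_0$ satisfies the bounds for free links by (F1).

It follows that $\partial_\alpha^k\Phi\lesssim\Upsilon$, and that there is a matrix $\Xi$ with
$$\partial_{ij}\Phi=\Xi_{ij}\quad(i\neq j),\qquad\langle\Xi\rangle\lesssim\Upsilon\quad(u,v\in\mathcal U). \tag{5.10}$$
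In Lemma A.1, the diagonal terms and the terms with $k\ge3$ contribute $\lesssim\mathbb E\Upsilon/N$. The remaining term is $N^{-1/2}$ times
$$\frac1{N^2}\sum_{i<j}c_\alpha\,\mathbb E\big[\tilde Z_\alpha\,\partial_\alpha^2\Phi+2\,\partial_\alpha\tilde Z_\alpha\,\partial_\alpha\Phi+\partial_\alpha^2\tilde Z_\alpha\,\Phi\big]. \tag{5.11}$$
This is $\lesssim\mathbb E\Upsilon$, which proves (2.4) for $\eta\le L\eta_*$. In the other cases $H$ is regular at all points involved, with $\Lambda\lesssim\Psi$ and with $\Psi=(N\eta)^{-1/2}$ or $\Psi=N^{-1/4}$. It remains to show that (5.11) is $\lesssim\Psi\,\mathbb E\Upsilon$.

*Step 3: products with an off-diagonal link.* Expand $\partial_\alpha^k\tilde Z_\alpha$ by Lemma A.2(a). Suppose a product contains a link with vectors $e_i$ and $e_j$ and left scale $y'$. The root mean square of this link over $i,j$ is $\lesssim\min(1,\Psi/\sqrt{y'})$. The links to its left contribute $\lesssim\omega(y')$, and those to its right contribute $\lesssim1$. The root mean square of the product is therefore $\lesssim\Lambda$.

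For $k=0$ and $k=2$ the vector $e_i$ occurs an odd number of times, so such a link always exists. For $k=1$ there remain products $\ell_{ii}\ell'_{jj}$ of two diagonal links. Up to reversal, each has the form $(f'Gf)_{ii}$ or $(f'f)_{ii}$, with $f'\in\{I,g_w\}$ and $f\in\{I,H,P,HP\}$.

*Step 4: products of diagonal links.* The function $\partial_\alpha\Phi$ is a test function with weight $\Upsilon$. This follows from Step 2, Lemma A.2 and the following bound for fields of the form (5.5):
$$|N\eta\,\nabla_Ys(z_l)|\le\frac CN\|\zeta\|\big(\|G(z_l)\xi\|+\|G(z_l)P\xi\|\big)\lesssim\Psi^2 .$$
In $\mathbb E[\ell_{ii}\ell'_{jj}\partial_\alpha\Phi]$, apply (5.7) to $\ell_{ii}$ if it contains $G$. Then apply the first two relations of (5.8) to the resulting factors $(fG)_{ii}$ and $G_{ii}$. For the present choices of $f$, the vector $\Pi fe_i$ equals $fe_i$ or $0$, according to the block of $i$. Lemma A.5 therefore replaces all remaining free diagonal entries by their block averages.

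With an error $\lesssim\Psi\,\mathbb E\Upsilon$, we have replaced $\ell_{ii}$ by
$$b_1+b_2\Pi_{ii}+b_3Q_{ii}.$$
The random coefficients $b_l\lesssim1$ do not depend on $i$, and multiplication by them preserves test functions. We treat $\ell'_{jj}$ in the same way.

What remains is a combination, with coefficients $\lesssim1$ that do not depend on $\alpha$, of nine sums
$$\frac1{N^2}\sum_{i,j}K_{ij}\Xi_{ij}.$$
Each $K$ is a deterministic matrix with bounded entries, so the sum of its singular values is $O(N^{3/2})$. We may assume that $\mathcal U$ contains the singular vectors of these nine matrices. By (5.10), each sum is then $\lesssim N^{-1/2}\Upsilon\le\Psi\Upsilon$. This gives the required bound for (5.11). $\Box$
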